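\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\rt}{rt}
\DeclareMathOperator{\pa}{par}
\DeclareMathOperator{\core}{core}
\def\eps{\varepsilon}
\def\Ot{\widetilde{O}}
\def\D{\mathcal{D}}
\def\N{\mathcal{N}}
\def\B{\mathcal{B}}
\def\one{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Computing the Entire Spectrum of a Stochastic Network\\ at Finite Temperature in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The eigenvalues of the generator of a stochastic network are the rates of its relaxation processes.
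Under detailed balance, their exponential orders in the zero-temperature limit can be read off from a minimum spanning tree.
At a fixed temperature, however, this estimate can be wrong by a power of the number of states.
We give a randomized algorithm that approximates every eigenvalue, with its correct index, within an absolute constant factor.
The number of arithmetic operations is nearly linear in the number of edges and does not depend on the rates.
No spectral gap, genericness, or low temperature is assumed.
Within the same cost, the algorithm attains any fixed relative accuracy for each eigenvalue that has only polylogarithmically many others within a constant factor of it.
The result covers all weighted graph Laplacians.
The main step is to turn metastable sets into an operator of exactly known trace.
Using it, one can count the eigenvalues below a threshold with an error that depends only on the number of eigenvalues near that threshold.
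\end{abstract}

\section{Introduction}
\label{sec:intro}
The object of this paper is an irreducible continuous-time Markov chain with a set $S$ of $n$ states, $m$ edges, and a generator $L$ in detailed balance with a positive vector $\pi$:
\begin{equation}
\label{db}
c_{xy}:=\pi_xL_{xy}=\pi_yL_{yx},\qquad x\neq y .
\end{equation}
We denote the eigenvalues of $-L$ by $0=\lambda_0<\lambda_1\le\ldots\le\lambda_{n-1}$.
The motivating example is a network representing an energy landscape. There the states are local minima with potentials $V_x$, the edges are saddles with potentials $V_{xy}$, and the rates at temperature $T$ are
\begin{equation}
\label{arr}
L_{xy}=\frac{k_{xy}}{k_x}\,e^{-(V_{xy}-V_x)/T}.
\end{equation}
Such networks are large and unstructured, and their rates span many orders of magnitude.
One would like to know all of their relaxation rates, and in particular where the spectral gaps are.

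For $T\to0$ the answer is well understood.
Wentzell \cite{wentzell} expressed the exponents $\Delta_k$ in $\lambda_k\asymp e^{-\Delta_k/T}$ through optimal $W$-graphs.
Bovier, Eckhoff, Gayrard and Klein \cite{bovier} obtained sharp estimates for low lying eigenvalues under a metastability hypothesis.
Cameron \cite{cam} showed that, for generic potentials, all of the $\Delta_k$ are found by cutting the minimum spanning tree in a suitable order.
Her computation for the Lennard-Jones-38 network also shows the limits of the asymptotic picture.
The eigenvalue of physical interest has index $245$, and its exponent differs from the next one by $0.0036$, whereas the temperatures of interest are near $0.1$.
In \cite{cam2,camgan}, selected eigenpairs were continued numerically to finite temperature.

At a fixed temperature, $\lambda_1$ can be approximated in nearly linear time \cite{st}, but block iteration for the first $k$ eigenvalues multiplies this cost by at least $k$.
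Fast methods for the whole spectrum approximate its distribution, either in the Wasserstein distance \cite{cksv,bkm} or as a histogram with approximate counts \cite{mnsuw}.
They do not determine individual eigenvalues: a count that is wrong by one can put $\lambda_k$ on the wrong side of an arbitrarily large gap.
With $M$ samples, the stochastic trace estimator \cite{hutch} counts $k$ eigenvalues with an error of order $\sqrt{k/M}$.
Deflation \cite{hpp} removes this error only after about $k$ matrix-vector products.
Hence these methods need quadratic time to locate all eigenvalues of a sparse network.

Another line of work compares $\lambda_k$ with the quality of $k$ disjoint sets.
The higher-order Cheeger inequality of Lee, Oveis Gharan and Trevisan \cite{lot} was recently brought to its sharp form by Li \cite{li}.
Its loss necessarily grows with $k$.
The fast clustering algorithms of \cite{psz,szz} take $k$ as an input, and their guarantees depend on it.
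We know of no earlier algorithm that approximates all eigenvalues of a general sparse network within a constant factor in subquadratic time.

We prove that nearly linear time suffices.
Cost is measured in exact arithmetic operations, square roots, comparisons, and random draws.
The symbol $\Ot$ hides a fixed power of $\log(n/\eps)$. We set $\lambda_j=0$ for $j<0$ and $\lambda_j=\infty$ for $j\ge n$.

\begin{theorem}
\label{main}
There exist an absolute constant $C_\ast$ and a randomized algorithm with the following property.
Given an irreducible generator $L$ satisfying Eq.~\eqref{db}, a number $0<\eps\le1/2$, and an integer $M\ge1$, the algorithm performs $\Ot(m+nM\eps^{-5})$ operations and returns $\tilde\lambda_1,\ldots,\tilde\lambda_{n-1}$.
With probability at least $1-1/n$, for all $k$ simultaneously,
\begin{gather}
\lambda_k/C_\ast\le\tilde\lambda_k\le C_\ast\lambda_k,\label{coarse}\\
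(1-\eps)\lambda_{k-e_k}\le\tilde\lambda_k\le(1+\eps)\lambda_{k+e_k},\qquad e_k:=\big\lfloor\sqrt{d_k/M}\big\rfloor,\label{fine}
\end{gather}
where $d_k$ is the number of eigenvalues in the interval $[\lambda_k/C_\ast,\,C_\ast\lambda_k]$.
\end{theorem}

With $\eps=1/2$ and $M=1$, Eq.~\eqref{coarse} gives the entire spectrum within a constant factor in $\Ot(m)$ operations.
Eq.~\eqref{fine} gives relative error at most $\eps$ whenever $d_k<M$. Thus the price of high accuracy depends on how crowded the spectrum is near $\lambda_k$, and not on $k$.
The constant $C_\ast$ produced by our proof is very large, and we make no claim about rounding errors or practical speed.

The proof has three parts.
First, the spanning tree construction of \cite{cam} tells us which states matter at which time scale. This reduces the problem to counting eigenvalues of sparse stochastic matrices of nearly linear total size.
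Second, suppose that such a matrix has $N$ eigenvalues near $1$ and $d$ eigenvalues that are near neither $0$ nor $1$. We find $N-O(d)$ disjoint metastable sets in nearly linear time, however large $N$ and $d$ are.
Third, from these sets we build an operator whose trace is known exactly and which is within $O(\sqrt{d+1})$ of the spectral projection in the Frobenius norm.
Subtracting it reduces the variance of the trace estimator from $O(N+d)$ to $O(d+1)$.

Several devices are borrowed.
Bottleneck estimates like Lemma~\ref{lem:tree} go back to Holley and Stroock \cite{hs}, and recursion on approximate Schur complements is used in \cite{dkprs}.
The spectral embedding and the bound on its mass in a ball come from \cite{lot}.
Rounds that shrink the number of missing directions by a constant factor appear in \cite{li} and in the work of Lau described there.
The Cauchy--Schwarz step in Lemma~\ref{lem:typical} resembles the local-to-global argument of \cite{brs}.
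Improving a set by one step of the chain and a level cut is an idea of Kun \cite{kun}, and bitwise decoding of a dominant coordinate is standard in data streams \cite{cm}.
The trace identity in Lemma~\ref{lem:Y} is a finite-dimensional index formula of the type found in \cite{ms,ass}.

Section~\ref{sec:prelim} fixes notation and lists the tools we quote.
Section~\ref{sec:theory} develops the three parts of the proof.
They are assembled into the algorithm in Section~\ref{sec:alg}.
Section~\ref{sec:appl} gives consequences for energy landscapes and graph Laplacians, and Section~\ref{sec:concl} concludes.
One technical lemma is proved in the Appendix.

\section{Networks with detailed balance and their Dirichlet forms}
\label{sec:prelim}
A \emph{network} is a connected graph with conductances $c_{xy}>0$ on its edges and masses $\pi_x>0$ on its states.
Its eigenvalues are those of the Dirichlet form relative to the weighted inner product:
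$$
\D(f)=\sum_{\{x,y\}}c_{xy}(f(x)-f(y))^2,\qquad \ip fg=\sum_x\pi_xf(x)g(x).
$$
For the conductances in Eq.~\eqref{db} they are the $\lambda_k$.
The vector $\pi$ is obtained from $L$ along any spanning tree, and its normalization is irrelevant.
Operator norms, Frobenius norms $\|\cdot\|_F$, and the order $\preceq$ refer to this inner product.
We put $\delta_x=\one_{\{x\}}/\pi_x$, so that $\ip f{\delta_x}=f(x)$, and $\N(t)=\#\{k\ge0:\lambda_k\le t\}$.

For $R\subseteq S$, the \emph{Schur complement} $\D_R(g)=\min\{\D(f):f|_R=g\}$ is the Dirichlet form of a network on $R$.
We say that the states outside $R$ have been \emph{eliminated}.
To \emph{merge} a set of states is to restrict the form to functions constant on it and to add up the masses.
Both operations preserve inequalities between forms.

\begin{theorem}[Durfee, Kyng, Peebles, Rao and Sachdeva {\cite[Section 2.2]{dkprs}}]
\label{schur}
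Given a network with $n'$ states and $m'$ edges, a subset $R$, and numbers $0<\alpha\le1/2$, $0<\beta<1$, one can compute conductances on $R$ with the following properties, which hold with probability at least $1-\beta$.
There are $O(|R|\alpha^{-2}\log(n'/\beta))$ edges, the Dirichlet form lies between $e^{-\alpha}\D_R$ and $e^{\alpha}\D_R$, and the cost is $(m'+n'\alpha^{-2})\,\mathrm{polylog}(n'/\beta)$.
\end{theorem}

Below, ``with high probability'' means with failure probability at most $(\eps/n)^A$, where the constant $A$ can be prescribed.
We need three more standard tools.

\emph{Sketching} \cite{ach}. Given polynomially many vectors, their inner products with $O(\log(n/\eps))$ independent vectors having random $\pm1$ coordinates in an orthonormal basis determine all of their norms within $1\%$, with high probability.

\emph{Trace estimation} \cite{hutch}. For such a random vector $z$ and a self-adjoint operator $X$, the variable $\ip z{Xz}$ has mean $\tr X$ and variance at most $2\|X\|_F^2$.
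Taking a median of means, $\Ot(M)$ applications of $X$ give $\tr X$ within $\|X\|_F/\sqrt M$, with high probability.

\emph{Step polynomials}. Let $\zeta=\delta/n^2$, where $\delta$ is an absolute constant fixed in Section~\ref{sec:wells}. For $0<a<b<1$ put
$$
p_{a,b}(u)=\sum_{i\ge q(a+b)/2}\binom qi u^i(1-u)^{q-i},\qquad q=\lceil 2(b-a)^{-2}\log(1/\zeta)\rceil .
$$
This polynomial maps $[0,1]$ into itself. By Hoeffding's inequality, $p_{a,b}\le\zeta$ on $[0,a]$ and $p_{a,b}\ge1-\zeta$ on $[b,1]$.
Its coefficients are computed once, in $O(q^2)$ operations.

\section{The spectrum, the spanning tree, and metastable wells}
\label{sec:theory}

\subsection{Escape rates given by the spanning tree}
We call $y$ \emph{deeper} than $x$ if $\pi_y>\pi_x$, breaking ties by a fixed order.
Run Kruskal's algorithm, inserting the edges in decreasing order of conductance.
When an edge joins two components, let $x$ and $y$ be their deepest states, with $y$ the deeper of the two.
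Set $\pa(x)=y$, let $b_x$ be the conductance of this edge, and let $C(x)$ be the component of $x$ just before the insertion.
For the deepest state $s_0$ of the network, set $b_{s_0}=0$ and $C(s_0)=S$.
The \emph{chain} of $x$ is the sequence $x,\pa(x),\pa(\pa(x)),\ldots,s_0$.

\begin{observation}
\label{obs}
Each $x\ne s_0$ is joined to $\pa(x)$ by a path whose conductances are all at least $b_x$.
The set $C(z)$ consists of the states whose chain contains $z$. Its deepest state is $z$, and every edge leaving it has conductance at most $b_z$.
\end{observation}

Number the states $s_0,\ldots,s_{n-1}$ so that the \emph{escape rates} $\tau_k:=b_{s_k}/\pi_{s_k}$ are nondecreasing, and put $\tau_n=\infty$.
All of this costs $\Ot(m)$ operations.
In the low-temperature setting of \cite{cam}, the $s_k$ are the sinks and the $C(s_k)$ are the associated Freidlin's cycles.
Let $R_k=\{s_0,\ldots,s_{k-1}\}$, and let $\rt_k(x)$ be the first state in the chain of $x$ that belongs to $R_k$.

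\begin{lemma}
\label{lem:tree}
For $1\le k\le n$, any function $f$ on $S$, and any function $g$ on $R_k$,
\begin{align}
\|f-f\circ\rt_k\|^2&\le n^4\,\D(f)/\tau_k,\label{fast}\\
\D(g\circ\rt_k)&\le n^2\tau_{k-1}\sum_{z\in R_k}\pi_zg(z)^2.\label{slow}
\end{align}
Consequently, $\tau_k/n^4\le\lambda_k\le n^2\tau_k$ for $1\le k\le n-1$.
\end{lemma}
\begin{proof}
Let $y$ precede $\rt_k(x)$ in the chain of $x$. Then $\pi_x\le\pi_y\le b_y/\tau_k$.
Observation~\ref{obs} and the Cauchy--Schwarz inequality give $\pi_x(f(y)-f(\pa(y)))^2\le n\D(f)/\tau_k$.
The chain has fewer than $n$ steps, so $\pi_x(f(x)-f(\rt_k(x)))^2\le n^3\D(f)/\tau_k$. Summing over $x$ gives Eq.~\eqref{fast}.

For $z\in R_k$, the set $E_z=\rt_k^{-1}(z)$ is $C(z)$ with the sets $C(z')$, $z'\in R_k\cap C(z)\setminus\{z\}$, removed.
An edge leaving $E_z$ therefore leaves $C(z')$ for some $z'\in R_k\cap C(z)$, possibly $z'=z$.
Its conductance is at most $b_{z'}\le\tau_{k-1}\pi_{z'}\le\tau_{k-1}\pi_z$.
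There are at most $n^2/2$ edges, and $(g(z)-g(z'))^2\le2g(z)^2+2g(z')^2$. This proves Eq.~\eqref{slow}.

The bounds on $\lambda_k$ follow from the min-max principle. For the lower one, apply Eq.~\eqref{fast} to functions vanishing on $R_k$. For the upper one, apply Eq.~\eqref{slow} to functions on $R_{k+1}$.
\end{proof}

\subsection{Reduction to a window of time scales}
Fix an interval $I=\{k',\ldots,k''\}\subseteq\{1,\ldots,n-1\}$.
We call the state $s_k$ \emph{slow} if $k<k'$, \emph{active} if $k\in I$, and \emph{fast} if $k>k''$.
Let $W_I^1=\{\rt_{k'}(x):x\text{ active}\}$, and let $W_I^0$ be the set of the remaining slow states.

\begin{definition}
The reduced network $G_I$ is obtained by eliminating the fast states, adding the mass of each fast state $x$ to that of $\rt_{k''+1}(x)$, and merging $W_I^0$, if it is nonempty, into one state.
Its offset is $o_I=\max\{|W_I^0|-1,0\}$.
The list $\lambda^I_0\le\ldots\le\lambda^I_{n-1}$ consists of $o_I$ zeros, then the eigenvalues of $G_I$, and then entries equal to $\infty$.
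\end{definition}

The network $G_I$ has at most $2|I|+1$ states. It captures the spectrum between the scales $\tau_{k'-1}$ and $\tau_{k''+1}$.

\begin{theorem}
\label{reduce}
For every $t>0$ and every $k$,
$$
\left|\frac t{t+\lambda_k}-\frac t{t+\lambda_k^I}\right|\le n\sqrt{\tau_{k'-1}/t}+n^2\sqrt{t/\tau_{k''+1}} .
$$
\end{theorem}
\begin{proof}
The case $k=0$ is trivial, so let $k\ge1$.
Put $R=R_{k''+1}$ and $\rt=\rt_{k''+1}$.
Let $\bar\lambda_k$ be the eigenvalues of $\D_R$ with the masses $\bar\pi_z=\pi(\rt^{-1}(z))$, and let $\bar\lambda_k=\infty$ for $k\ge|R|$.
With $E$ ranging over the $(k+1)$-dimensional spaces of functions on $S$, and $f$ over the nonconstant elements of $E$,
$$
\lambda_k^{-1/2}=\max_E\min_f\frac{\|f\|}{\sqrt{\D(f)}},\qquad
\bar\lambda_k^{-1/2}=\max_E\min_f\frac{\|f\circ\rt\|}{\sqrt{\D(f)}} .
$$
The second formula holds because $\|f\circ\rt\|$ is the $\bar\pi$-norm of $f|_R$, while $\D(f)\ge\D_R(f|_R)$ with equality for harmonic extensions.
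By Eq.~\eqref{fast}, $|\lambda_k^{-1/2}-\bar\lambda_k^{-1/2}|\le n^2/\sqrt{\tau_{k''+1}}$.

Next, let $g$ be a function on $R$ supported in $W_I^0$.
The function $g\circ\rt_{k'}$ agrees with $g$ on $R$, since both vanish at the active states.
So Eq.~\eqref{slow} gives $\D_R(g)\le n^2\tau_{k'-1}\|g\|_{\bar\pi}^2$.
For an arbitrary $g$ on $R$, let $g^{\rm av}$ be the result of replacing its values on $W_I^0$ by their $\bar\pi$-average.
This is an orthogonal projection, and the form $g\mapsto\D_R(g^{\rm av})$ has the eigenvalues $\lambda^I_k$, $k<|R|$. Moreover,
$$
\big|\sqrt{\D_R(g)}-\sqrt{\D_R(g^{\rm av})}\big|\le\sqrt{\D_R(g-g^{\rm av})}\le n\sqrt{\tau_{k'-1}}\,\|g\|_{\bar\pi}.
$$
Hence $|\bar\lambda_k^{1/2}-(\lambda_k^I)^{1/2}|\le n\sqrt{\tau_{k'-1}}$ for $k<|R|$. For $k\ge |R|$ both entries are $\infty$.
It remains to note that $1/(1+u^2)$ is $1$-Lipschitz as a function of $u$ and as a function of $1/u$, and to take $u=\sqrt{\lambda/t}$.
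\end{proof}

\subsection{Wells of a stochastic matrix}
\label{sec:wells}
For the rest of Section~\ref{sec:theory}, $K$ is a stochastic matrix on a set $\Omega$ with at most $n$ states.
It is reversible with respect to masses that we again call $\pi$, and it satisfies $0\preceq K\preceq I$.
The number of its nonzero entries is $\nnz(K)$.
We write
$$
K(x,A)=\sum_{y\in A}K_{xy},\qquad w(x,y)=\pi_xK_{xy},\qquad w(A,A')=\sum_{x\in A,\,y\in A'}w(x,y).
$$
The principal submatrix on $A$ is $K_A$, and $\kappa_2(A)$ is its second largest eigenvalue, or zero if $|A|\le1$.
Functions on subsets are extended by zero.
If $f$ is supported in $A$ and $g$ in $A'$, the Cauchy--Schwarz inequality gives
\begin{equation}
\label{test}
|\ip f{Kg}|\le\max_{x\in A}K(x,A')^{1/2}\,\|f\|\,\|g\|.
\end{equation}

We use small absolute constants $\xi$, $\gamma$, $\delta$, chosen in this order, each sufficiently small in terms of the previous ones. We put $\eta=\gamma^2/9$.
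In Sections~\ref{sec:wells}, \ref{sec:embed} and the Appendix, the constants in $O(\cdot)$ do not depend on them, except in operation counts.

Let $\Pi_+$ and $\Pi_0$ be the spectral projections of $K$ for $[1-\delta,1]$ and $(\delta,1-\delta)$, and let
$$
N=\operatorname{rank}\Pi_+,\qquad d=\operatorname{rank}\Pi_0,\qquad \mu(A)=\sum_{x\in A}\pi_x\|\Pi_0\delta_x\|^2 .
$$
Then $\mu(\Omega)=d$, and $\|\Pi_0f\|^2\le\mu(A)\|f\|^2$ for $f$ supported in $A$. Nothing is assumed about the sizes of $N$ and $d$.

\begin{definition}
A set $C\subseteq\Omega$ is closed if $K(x,C)\ge1-\eta$ for every $x\in C$.
A well is a nonempty closed set $C$ with $\kappa_2(C)\le0.8$.
\end{definition}

A union of closed sets is closed, so every set $A$ has a largest closed subset $\core(A)$.
It is found by repeatedly deleting a state that violates the condition.
For a family of disjoint sets this takes $O(\nnz(K))$ operations in total.

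Closedness is required at every state, and not only on average. Because of this, the error caused by removing wells does not grow with their number.

\begin{lemma}
\label{lem:residual}
Let $C_1,\ldots,C_r$ be disjoint wells, and let $B$ be the complement of their union.
Then $r\le N+d$. The matrix $K_B$ has at least $N-r$ eigenvalues in $[1-\gamma,1]$ and at most $N-r+d$ eigenvalues in $(\gamma,1]$.
Moreover, $\ip f{Kf}\ge(1-\gamma)\|f\|^2$ for $f$ in the span of the $\one_{C_i}$.
\end{lemma}
\begin{proof}
Let $K'=K_{C_1}\oplus\ldots\oplus K_{C_r}\oplus K_B$.
The entries of $K$ joining different wells form a nonnegative self-adjoint matrix with row sums at most $\eta$, so its norm is at most $\eta$.
By Eq.~\eqref{test}, the entries joining the wells with $B$ form a matrix of norm at most $\sqrt\eta$.
Thus $\|K-K'\|\le2\gamma/3$.
By Weyl's inequalities, $K'$ has at least $N$ eigenvalues in $[1-\gamma,1]$ and at most $N+d$ in $(\gamma,1]$.
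Each block $K_{C_i}$ has exactly one eigenvalue in $[1-\gamma,1]$, which gives the counting statements.
Finally, $\ip f{K'f}\ge(1-\eta)\|f\|^2$ on the span of the indicators.
\end{proof}

The next lemma produces a closed set from a set whose leakage is small only on average, and may be much larger than $\eta$.
Its proof is in the Appendix.

\begin{lemma}
\label{lem:round}
Let $A\ne\emptyset$ and $A'=\{x:K(x,A)>0.99\}$.
Suppose that $w(A,\Omega\setminus A)\le10^{-3}\pi(A)$, $\kappa_2(A')\le0.8$, and $\mu(A\cup A')\le\delta^2$.
Then $\core(A')\neq\emptyset$.
\end{lemma}

\subsection{Construction of wells using the spectral embedding}
\label{sec:embed}
Let $B$ be the set of states left after removing $r$ disjoint wells. For $x,y\in B$ put
$$
P=p_{0.01,\,0.02}(K_B),\qquad F_x=P\delta_x,\qquad \nu_x=\pi_x\|F_x\|^2,\qquad
\rho_{xy}=\frac{2\ip{F_x}{F_y}}{\|F_x\|^2+\|F_y\|^2},
$$
with $\rho_{xy}=0$ if both vectors vanish. Note that $\nu_x\le1$, $|\rho_{xy}|\le1$, and
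\begin{equation}
\label{rho}
\|F_x-F_y\|^2=(\|F_x\|^2+\|F_y\|^2)(1-\rho_{xy}).
\end{equation}
For $F_x\neq0$, define a function $h_x$ on $B$ and a number $\chi_x\ge0$ by
$$
h_x(y)=\frac{\ip{F_x}{F_y}}{\|F_x\|},\qquad
\chi_x=1-\ip{h_x}{K_Bh_x}+\sum_{y\in B}\pi_yh_x(y)^2(1-\rho_{xy}).
$$
Since $h_x=PF_x/\|F_x\|$, we have $\|h_x\|\le1$.
A small $\chi_x$ means that $h_x$ is nearly invariant and is concentrated on states embedded close to $x$.

\begin{lemma}
\label{lem:typical}
Let $\ell=N-r\ge1$ and $d\le\gamma\ell$. Then the states with $\chi_x\le\xi$ have total $\nu$-mass at least $\ell/2$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:residual}, the top $\ell$ eigenvalues of $K_B$ are at least $1-\gamma$, and all but the top $\ell+d$ are at most $\gamma$. Therefore
\begin{equation}
\label{traces}
\tr P^2,\ \ \tr P^4,\ \ \tr(P^4K_B)\ =\ (1+O(\gamma))\ell,\qquad \tr(P^2(I-K_B))=O(\gamma)\ell .
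\end{equation}
In particular, $\sum_x\nu_x=\tr P^2=(1+O(\gamma))\ell$, and
$$
\sum_x\nu_x(1-\ip{h_x}{K_Bh_x})=\tr P^2-\tr(P^4K_B)=O(\gamma)\ell .
$$

To treat the other term in $\chi_x$, we compare the kernel $\ip{F_x}{F_y}$ of $P^2$ with
$$
\Gamma_{xy}=\ip{F_x}{F_y}\,\frac{1+\rho_{xy}}2,\qquad(\Gamma f)(x)=\sum_y\Gamma_{xy}f(y)\pi_y .
$$
The kernel $\Gamma$ is positive semidefinite, by the Schur product theorem and the identity $1/(a+b)=\int_0^\infty e^{-au}e^{-bu}du$.
Its diagonal is $\Gamma_{xx}=\|F_x\|^2$. By Eq.~\eqref{rho},
$$
\Gamma_{xx}+\Gamma_{yy}-2\Gamma_{xy}=\tfrac12(\|F_x\|^2+\|F_y\|^2)(1-\rho_{xy})(2+\rho_{xy})\le\tfrac32\|F_x-F_y\|^2 .
$$
For any symmetric kernel on $B$,
$$
\tr(\Gamma(I-K_B))=\frac12\sum_{x,y\in B}w(x,y)(\Gamma_{xx}+\Gamma_{yy}-2\Gamma_{xy})+\sum_{x\in B}\pi_xK(x,\Omega\setminus B)\Gamma_{xx}.
$$
Applying this to both kernels gives $\tr(\Gamma(I-K_B))\le\frac32\tr(P^2(I-K_B))=O(\gamma)\ell$.

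Let $\Pi$ be the spectral projection of $K_B$ for $(\gamma,1]$. Its rank is at most $\ell+d$, and $I-K_B\succeq(1-\gamma)(I-\Pi)$.
Hence $\tr(\Gamma\Pi)\ge\tr\Gamma-O(\gamma)\ell=(1-O(\gamma))\ell$.
By the Cauchy--Schwarz inequality,
$$
\tr\Gamma^2\ge\frac{(\tr\Gamma\Pi)^2}{\ell+d}\ge(1-O(\gamma))\ell .
$$
Since $(1-\rho)/2\le1-((1+\rho)/2)^2$ on $[-1,1]$, we conclude from Eq.~\eqref{traces} that
$$
\sum_{x,y}\pi_x\pi_y\ip{F_x}{F_y}^2(1-\rho_{xy})\le2(\tr P^4-\tr\Gamma^2)=O(\gamma)\ell .
$$
Thus $\sum_x\nu_x\chi_x=O(\gamma)\ell$. As $\gamma$ is much smaller than $\xi$, Markov's inequality finishes the proof.
\end{proof}

The following procedure grows wells from random seeds. States are identified with binary strings of length $\lceil\log_2n\rceil$.

\medskip
\noindent{\bf Algorithm 1:} Construction of wells\\
{\bf Initialization.} Set $B=\Omega$ and start with an empty list of wells.\\
{\bf Repeat} $O(\log(n/\eps))$ times, while $B\neq\emptyset$:
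\begin{enumerate}
\item Sketch the vectors $F_x$, so that all $\|F_x\|$ and $\|F_x-F_y\|$ can be estimated within $1\%$. Let $\varphi_x$ be the estimate of $\|F_x\|$.
\item Put each $x\in B$ into the seed set $\Sigma$ independently with probability $\min\{1,\frac34\xi\pi_x\varphi_x^2\}$.
\item For each bit position $i$, each $b\in\{0,1\}$, and each $y\in B$, estimate within $1\%$ the Euclidean norm of the vector $(\ip{F_s}{F_y}/\varphi_s)_s$, where $s$ runs over the seeds whose $i$-th bit is $b$.
Set the $i$-th bit of the \emph{label} of $y$ to the value $b$ with the larger estimate.
\item For $s\in\Sigma$, let $A_s$ be the set of $y\in B$ with label $s$ for which the estimate of $\|F_y-F_s\|$ is at most $0.015\,\varphi_s$. Let $A_s'=\{x:K(x,A_s)>0.99\}$.
\item Add every nonempty $\core(A_s')$ to the list and remove it from $B$.
\end{enumerate}

The vectors $F_x$ are never formed.
One application of $P$ gives $\ip z{F_x}=(Pz)(x)$ for all $x$.
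In Step 3, the function $P^2\sum_s\pm\delta_s/\varphi_s$ gives one sketch coordinate for all $y$ at once.
The sets $A_s$ are disjoint, and hence so are the $A_s'$. Therefore a round costs $\Ot(\nnz(K))$ operations.

\begin{theorem}
\label{wells}
There is an absolute constant $C_1$ such that, with high probability, Algorithm 1 returns $r\ge N-C_1d$ disjoint wells. Its cost is $\Ot(\nnz(K))$.
\end{theorem}
\begin{proof}
Consider a round that starts with $r$ disjoint wells and in which the sketches are accurate.
Let $\B_s(u)=\{y\in B:\|F_y-F_s\|\le u\|F_s\|\}$. Then $A_s\subseteq\B_s(0.02)$, and $A_s$ contains every state of $\B_s(0.01)$ with label $s$.
On $\B_s(0.02)$ we have $h_s(y)\ge0.98\|F_s\|$ and $\|F_y\|\le1.02\|F_s\|$. Hence
\begin{equation}
\label{ball}
\nu(\B_s(0.02))\le(1.02/0.98)^2\|h_s\|^2\le1.09 .
\end{equation}

\emph{Every set added to the list is a well.}
A state $x$ in an earlier well has $K(x,B)\le\eta$, so $A_s'\subseteq B$.
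By the choice of $P$, we have $K_B\preceq P^2+0.025I$.
So the two largest eigenvalues of $K_{A_s}$ sum to at most $\nu(A_s)+0.05$, and Eq.~\eqref{ball} gives $\kappa_2(A_s)\le0.57$.
Let $f$ be supported in $A_s'$, with $f_1=f\one_{A_s}$ orthogonal to the top eigenvector of $K_{A_s}$, and put $f_2=f-f_1$.
Since $K(x,\Omega\setminus A_s)<0.01$ on $A_s'$, Eq.~\eqref{test} gives
$$
\ip f{Kf}=\ip{f_1}{Kf_1}+\ip{f_1}{Kf_2}+\ip f{Kf_2}\le0.77\|f\|^2 .
$$
Only one linear condition was imposed on $f$, so $\kappa_2(A_s')\le0.8$. By interlacing, the same bound holds for $\core(A_s')$.

\emph{Many seeds are good.}
Put $C_1=32/(\xi\delta^2)$ and suppose that $\ell=N-r>C_1d$.
Fix an accurate outcome of Step 1. Each $x$ is then a seed with probability between $\xi\nu_x/2$ and $\xi\nu_x$.
For a state $s$ with $F_s\ne0$, let $H_s(y)=\sum_{x\in\Sigma\setminus\{s\}}h_x(y)^2$. This is independent of the event $s\in\Sigma$, and
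$$
\mathbb E H_s(y)\le\xi\sum_x\pi_x\ip{F_x}{F_y}^2=\xi\|PF_y\|^2\le\xi\|F_y\|^2 .
$$
Call $y\in\B_s(0.01)$ \emph{masked} for $s$ if $h_s(y)^2<2H_s(y)$.
By Eq.~\eqref{ball}, the sum of $\pi_yh_s(y)^2$ over the masked states has expectation at most $2.2\xi$.
Call a seed $s$ \emph{good} if this sum is at most $5\xi$ and $\chi_s\le\xi$.
By Markov's inequality and Lemma~\ref{lem:typical}, the expected number of good seeds is at least $\xi\ell/8$.

\emph{Most good seeds produce wells.}
Let $s$ be good and put $a=\|F_s\|$.
If $y\in\B_s(0.01)$ is not masked, then the coordinate $s$ decides every comparison in Step 3, so $y\in A_s$.
We estimate $h_s-a\one_{A_s}$ on three sets.
On $A_s$, Eq.~\eqref{rho} gives
$$
(h_s(y)-a)^2\le\|F_y-F_s\|^2\le3h_s(y)^2(1-\rho_{sy}).
$$
Outside $\B_s(0.01)$, it gives $1-\rho_{sy}\ge(100^2+101^2)^{-1}$.
All remaining states are masked. Consequently,
$$
\|h_s-a\one_{A_s}\|^2=O(\chi_s)+5\xi=O(\xi).
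$$
Since $\|h_s\|\le1$ and $\ip{h_s}{K_Bh_s}\ge1-\xi$, it follows that $a^2\pi(A_s)\le1+O(\sqrt\xi)$ and $a^2w(A_s,A_s)\ge1-O(\sqrt\xi)$.
For small $\xi$, the set $A_s$ is thus nonempty and $w(A_s,\Omega\setminus A_s)\le10^{-3}\pi(A_s)$.
By disjointness, $\sum_s\mu(A_s\cup A_s')\le2d$. So at most $2d/\delta^2\le\xi\ell/16$ seeds have $\mu(A_s\cup A_s')>\delta^2$.
Every other good seed yields a well, by Lemma~\ref{lem:round}.

\emph{Number of rounds.}
Let $\Psi=N+d-r$ as long as all sketches have been accurate and $N-r>C_1d$, and let $\Psi=0$ afterwards.
If $\Psi\ne0$, then $1\le\Psi\le2\ell$.
In such a round, an inaccurate Step 1 makes $\Psi$ zero.
Otherwise, the new value of $\Psi$ is at most the old one, minus the number of good seeds, plus $\xi\ell/16$, plus $n$ if Step 3 is inaccurate.
The last event has probability at most $\xi/(32n)$.
Hence each round multiplies the expectation of $\Psi$ by at most $1-\xi/64$.
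Initially $\Psi\le n$, so $\Psi=0$ after $O(\xi^{-1}\log(n/\eps))$ rounds with high probability.
All sketches are also accurate with high probability, and the theorem follows.
\end{proof}

\subsection{Counting eigenvalues using wells}
From now on, constants in $O(\cdot)$ may depend on $\xi$, $\gamma$ and $\delta$.
The number of wells can differ from $N$ by a large multiple of $d$, so it is not yet a usable count.
The orthogonal projection $Q$ onto the span of their indicators is not directly usable either, because $\|Q-\Pi_+\|_F^2$ can be proportional to $N$.
We correct $Q$ without changing its trace.

\begin{lemma}
\label{lem:Y}
Let $r\ge N-C_1d$ disjoint wells be given. Put $P=p_{\delta,1-\delta}(K)$, $j=\lceil\log_2(1/\zeta)\rceil$, and
\begin{equation}
\label{Y}
Y=I-(I-PQP)^j+(Q-QP^2Q)^j .
\end{equation}
Then $Y$ is self-adjoint, it can be applied to a vector in $\Ot(\nnz(K))$ operations, and
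$$
\tr Y=r,\qquad \|Y-\Pi_+\|_F^2=O(d+1).
$$
\end{lemma}
\begin{proof}
Self-adjointness and the cost are clear.
For $i\ge1$ we have $\tr(PQP)^i=\tr(QP^2Q)^i$. Expanding both powers in Eq.~\eqref{Y} therefore gives $\tr Y=\tr Q=r$.

Let $P'=\Pi_++P\Pi_0$, and define $Y'$ by Eq.~\eqref{Y} with $P'$ in place of $P$.
Since $\|P-P'\|\le\zeta$, we have $\|Y-Y'\|_F\le4j\zeta\sqrt n=O(1)$.
Put $\bar\Pi=\Pi_++\Pi_0$. The operator $P'QP'$ acts within the range of $\bar\Pi$, so
\begin{equation}
\label{split}
Y'-\Pi_+=\Pi_0-(\bar\Pi-P'QP')^j+(Q-QP'^2Q)^j .
\end{equation}
The functions $f$ in the range of $Q$ with $\Pi_0f=0$ form a space of dimension at least $r-d$. For them, Lemma~\ref{lem:residual} gives
$$
\|P'f\|^2=\|\Pi_+f\|^2\ge\ip f{Kf}-\delta\|f\|^2\ge\tfrac12\|f\|^2 .
$$
So $QP'^2Q$ has at least $r-d$ eigenvalues in $[1/2,1]$. The same is true of $P'QP'$, which has the same nonzero eigenvalues.
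The ranks of $\bar\Pi$ and $Q$ are $N+d$ and $r$.
Hence the three terms on the right of Eq.~\eqref{split} have squared Frobenius norms at most
$$
d,\qquad N+2d-r+n4^{-j},\qquad d+n4^{-j}.
$$
Each of these is $O(d+1)$.
\end{proof}

In the next statement, $\#\{\cdot\}$ counts the eigenvalues $\kappa$ of $K$ with multiplicity.

\begin{theorem}
\label{count}
Let $M\ge1$, $0<\eps_1\le1/4$, and $e=\lfloor\sqrt{d/M}\rfloor$.
In $\Ot(M\eps_1^{-2}\nnz(K))$ operations one can compute integers $N^{\rm c}$ and $N^{\rm f}$ such that, with high probability,
\begin{gather}
\#\{\kappa\ge1-\delta/2\}\le N^{\rm c}\le\#\{\kappa>\delta/2\},\label{Nc}\\
\#\{\kappa\ge\tfrac12+\eps_1\}-e\le N^{\rm f}\le\#\{\kappa>\tfrac12-\eps_1\}+e .\label{Nf}
\end{gather}
\end{theorem}
\begin{proof}
Run Algorithm 1 and form $Y$. For a polynomial $p$ mapping $[0,1]$ into itself, put
$$
v(p)=d+\sum_{\kappa\le\delta}p(\kappa)^2+\sum_{\kappa\ge1-\delta}(1-p(\kappa))^2\ \ge\ \|p(K)-\Pi_+\|_F^2 .
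$$
By Lemma~\ref{lem:Y}, $\tr p(K)=r+\tr(p(K)-Y)$ and $\|p(K)-Y\|_F^2=O(v(p)+1)$.
We apply the trace estimator to $p(K)-Y$, with a sufficiently large constant times $M$ samples per mean. This gives $\tr p(K)$ with an error of at most
\begin{equation}
\label{err}
\tfrac1{10}\sqrt{(v(p)+1)/M}.
\end{equation}

For $N^{\rm f}$, take $p=p_{1/2-\eps_1,\,1/2+\eps_1}$ and round the estimate to the nearest integer.
Here $v(p)\le d+1$, and $\tr p(K)$ lies within $n\zeta\le0.01$ of the interval between the two counts in Eq.~\eqref{Nf}.
With $u=\sqrt{d/M}$, the rounded value is within $\lfloor0.1u+0.66\rfloor\le\lfloor u\rfloor$ of this interval.

For $N^{\rm c}$, we use a polynomial with a plateau at height $1/2$:
$$
p=\tfrac12\,(p_{\delta/2,\,\delta}+p_{1-\delta,\,1-\delta/2}),\qquad \beta=\sum_\kappa\min\{p(\kappa),1-p(\kappa)\}.
$$
We have $p\le2/3$ on $[0,1-\delta]$ and $p\ge1/3$ on $[\delta,1]$. Hence $v(p)\le3\beta$, and the error \eqref{err} is at most $\beta+0.1$.
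On the other hand,
\begin{align*}
\tr p(K)-\beta&=\sum_\kappa\max\{2p(\kappa)-1,0\}\ge\#\{\kappa\ge1-\delta/2\}-2n\zeta,\\
\tr p(K)+\beta&=\sum_\kappa\min\{2p(\kappa),1\}\le\#\{\kappa>\delta/2\}+2n\zeta .
\end{align*}
So the estimate, rounded to the nearest integer, satisfies Eq.~\eqref{Nc}.
\end{proof}

The plateau is what removes the need for a gap. Each eigenvalue that contributes to the noise also moves $\tr p(K)$ away from both ends of the allowed interval, and the second effect is the larger one.

\section{An algorithm for computing the spectrum at finite temperature}
\label{sec:alg}
Set
$$
\eps_1=\delta\eps/2,\qquad C_0=4/\delta,\qquad \Lambda_0=100C_0^2n^4,\qquad \Lambda=16\Lambda_0n^4/\eps_1^2 .
$$
Split $\{1,\ldots,n-1\}$ greedily into consecutive blocks $J_1,J_2,\ldots$.
Each block starts at the first unassigned index, whose escape rate we call $u_i$, and contains all unassigned $k$ with $\tau_k\le\Lambda u_i$.
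Let $v_i$ be the largest escape rate in $J_i$, and let $I_i=J_{i-1}\cup J_i\cup J_{i+1}$, where missing blocks are empty.
If $I_i=\{k',\ldots,k''\}$, then
\begin{equation}
\label{sep}
\tau_{k'-1}\le u_i/\Lambda,\qquad \tau_{k''+1}\ge\Lambda v_i .
\end{equation}

There may be order $n$ blocks, so we cannot afford to build each $G_{I_i}$ from the original network.

\begin{lemma}
\label{lem:all}
In $\Ot(m+n\eps^{-2})$ operations one can compute, for all $i$, the states, masses, and offset of $G_{I_i}$, together with $\Ot(|I_i|\eps^{-2})$ conductances whose Dirichlet form is within a factor $e^{\pm\eps_1/4}$ of that of $G_{I_i}$, with high probability.
\end{lemma}
\begin{proof}
Let $J\subseteq I$ be intervals. We first show that $G_J$ can be obtained from $G_I$.
Every state that is slow for $I$ is slow for $J$.
If the first $J$-slow state in the chain of a $J$-active state $x$ is not $I$-active, it is also the first $I$-slow state in that chain.
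Hence $W_J^1$ consists of $I$-active states and states of $W_I^1$, and $W_I^0\subseteq W_J^0$.
So $G_J$ results from $G_I$ by eliminating the $I$-active states that are fast for $J$, moving their masses, and merging $W_J^0$.

For each $I$-active state $x$, we store the first state after $x$ in its chain that is not fast for $I$. It is active or belongs to $W_I^1$.
One traversal of the forest formed by these pointers gives the pointers for $J$, the set $W_J^1$, the new masses, and the offset. This takes $O(|I|)$ operations.

Now form a balanced binary tree whose leaves are the blocks.
To the node covering $J_i,\ldots,J_{i'}$, assign the interval $J_{i-1}\cup\ldots\cup J_{i'+1}$.
The reduced network at the root is the original one, and we sparsify it by Theorem~\ref{schur}.
We pass from each node to its children by merging and applying Theorem~\ref{schur} with $\alpha$ a small multiple of $\eps_1/\log n$.
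The errors multiply along a branch, and their product is within $e^{\pm\eps_1/4}$.
A node with interval $I$ costs $\Ot(|I|\eps^{-2})$.
At each depth, every block lies in at most three intervals. This gives the total cost.
\end{proof}

Next we convert such a network into a stochastic matrix.
Let $\mathcal L$ be the Laplacian matrix of its conductances, $D$ the diagonal matrix of its masses, and $t>0$.
Attach to each state $x$ a copy of it, by an edge of conductance $tD_{xx}$.
The Schur complement on the copies has the matrix
$$
H=tD-t^2D(\mathcal L+tD)^{-1}D .
$$
The eigenvalues of $t^{-1}D^{-1}H$ are $\lambda/(t+\lambda)$, where $\lambda$ runs over the eigenvalues of the network.
Let $\widetilde H$ be the approximation of $H$ given by Theorem~\ref{schur} with $\alpha=\eps_1/8$, and put
\begin{equation}
\label{Kt}
K_t=I-(1-\alpha)\,t^{-1}D^{-1}\widetilde H .
\end{equation}
Then $K_t$ is reversible with respect to the masses, and $0\preceq K_t\preceq I$. Its eigenvalues are within $\eps_1/4$ of the numbers $t/(t+\lambda)$.
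Its rows sum to one and its off-diagonal entries are nonnegative. The diagonal entries are nonnegative as well, because $K_t\succeq0$. So $K_t$ is stochastic.

\medskip
\noindent{\bf Algorithm 2:} Calculation of the spectrum\\
{\bf Initialization.} Compute $\pi$, the escape rates, the blocks, and the networks of Lemma~\ref{lem:all}.\\
{\bf For} each block $J_i$:
\begin{enumerate}
\item Form the geometric grid with ratio $1+\eps/4$ in $[u_i/\Lambda_0,\,\Lambda_0v_i]$, starting at the left end.
\item For each grid point $t$, build $K_t$ from the approximation of $G_{I_i}$. Apply Theorem~\ref{count} to $K_t$, and add the offset $o_{I_i}$ to both counts. Call the results $N^{\rm c}(t)$ and $N^{\rm f}(t)$.
\item For each $k\in J_i$, let $\hat\lambda_k$ be the smallest grid point with $N^{\rm c}(t)>k$.
\item Among the grid points in $[\hat\lambda_k/(4C_0),\,4C_0\hat\lambda_k]$, let $\tilde\lambda_k$ be the smallest one with $N^{\rm f}(t)>k$. If there is none, let $\tilde\lambda_k$ be the largest one.
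\end{enumerate}
{\bf end for}

\begin{proof}[Proof of Theorem~\ref{main}]
Each grid has $\Ot(\eps^{-1})$ points, $\nnz(K_t)=\Ot(|I_i|\eps^{-2})$, and $\sum_i|I_i|\le3n$.
By Lemma~\ref{lem:all} and Theorems~\ref{schur} and \ref{count}, the total cost is $\Ot(m+nM\eps^{-5})$.
There are $\Ot(n/\eps)$ calls to randomized subroutines, so all of them succeed with probability at least $1-1/n$.
We assume that they do. (A run that exceeds the operation bound is aborted.)

Fix a grid point $t$ of the block $J_i$.
List the eigenvalues of $K_t$ in decreasing order, preceded by $o_{I_i}$ ones and followed by zeros, as $\kappa_0\ge\ldots\ge\kappa_{n-1}$.
We compare $\kappa_k$ with $t/(t+\lambda_k)$.
By Eq.~\eqref{sep}, the error in Theorem~\ref{reduce} is at most $\eps_1/2$.
The approximation in Lemma~\ref{lem:all} contributes at most $\eps_1/16$, and that in Eq.~\eqref{Kt} at most $\eps_1/4$. Thus
$$
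\left|\kappa_k-\frac t{t+\lambda_k}\right|\le\eps_1\le\frac\delta4\qquad\text{for all }k .
$$
Theorem~\ref{count} now gives
\begin{gather}
\N(t/C_0)\le N^{\rm c}(t)\le\N(C_0t),\label{c2}\\
\N((1-\eps/4)t)-e(t)\le N^{\rm f}(t)\le\N((1+\eps/4)t)+e(t),\label{f2}
\end{gather}
where $e(t)=\lfloor\sqrt{d(t)/M}\rfloor$ and $d(t)$ is the number of eigenvalues of $-L$ in $(t/C_0,C_0t)$.

Let $k\in J_i$. By Lemma~\ref{lem:tree}, the range of the grid contains $[\lambda_k/(100C_0^2),\,100C_0^2\lambda_k]$.
By Eq.~\eqref{c2}, $N^{\rm c}(t)\le k$ for $t<\lambda_k/C_0$, and $N^{\rm c}(t)>k$ for $t\ge C_0\lambda_k$.
Hence $\lambda_k/C_0\le\hat\lambda_k\le2C_0\lambda_k$.
The interval in Step 4 therefore contains $[\lambda_k/2,4\lambda_k]$ and lies in $[\lambda_k/(4C_0^2),\,8C_0^2\lambda_k]$.
With $C_\ast=8C_0^3$, this proves Eq.~\eqref{coarse}. It also shows that $e(t)\le e_k$ throughout this interval.

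If $N^{\rm f}(\tilde\lambda_k)>k$, then Eq.~\eqref{f2} gives $\lambda_{k-e_k}\le(1+\eps/4)\tilde\lambda_k$.
Otherwise $\tilde\lambda_k$ is the last grid point of the interval, and $\tilde\lambda_k\ge\lambda_k$.
Either way, the lower bound in Eq.~\eqref{fine} holds.
If $\tilde\lambda_k$ is the first grid point of the interval, then $\tilde\lambda_k\le\lambda_k$.
Otherwise the previous point $t=\tilde\lambda_k/(1+\eps/4)$ has $N^{\rm f}(t)\le k$, and Eq.~\eqref{f2} gives $\lambda_{k+e_k}>(1-\eps/4)t$.
Since $(1+\eps/4)/(1-\eps/4)\le1+\eps$, the upper bound follows.
\end{proof}

\section{Application to energy landscapes and graph Laplacians}
\label{sec:appl}
For the rates \eqref{arr}, the spanning tree gives the exponents $\Delta_k=-\lim_{T\to0}T\log\lambda_k$.
At a fixed temperature it misses entropic effects, even in the simplest examples.
On a path with unit rates all of the $\tau_k$, $k\ge1$, equal one, while $\lambda_1$ is of order $n^{-2}$.
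Theorem~\ref{main} accounts for all such effects up to a factor that does not depend on the network.

\begin{corollary}
Consider a network with the rates \eqref{arr}. The following statements hold with probability at least $1-1/n$, and the operation counts do not depend on $T$.
\begin{description}
\item[$(i)$] At any $T>0$, $\Ot(m)$ operations give all effective barriers $-T\log\lambda_k$ within $T\log C_\ast$, and all ratios $\lambda_{k+1}/\lambda_k$, $k\ge1$, within a factor $C_\ast^2$.
\item[$(ii)$] Suppose that fewer than $M$ of the exponents $\Delta_k$ share any one value. Then, for each sufficiently small $T$, $\Ot(m+nM\eps^{-5})$ operations give all eigenvalues with relative error at most $\eps$.
\end{description}
\end{corollary}
\begin{proof}
Claim $(i)$ is Eq.~\eqref{coarse}.
In Claim $(ii)$, eigenvalues with different exponents differ by more than the factor $C_\ast$ once $T$ is small. Then $d_k<M$ and $e_k=0$ for all $k$.
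\end{proof}

Claim $(i)$ locates every large spectral gap together with its exact index. This is the question examined in \cite{cam} in the limit $T\to0$.
Claim $(ii)$ includes the prefactors and allows ties among the potentials of minima and saddles.

Taking $\pi_x=1$, or $\pi_x=\sum_yc_{xy}$, and treating the connected components separately, we obtain the following.

\begin{corollary}
For any graph with $n$ vertices, $m$ edges, and positive weights, all eigenvalues of the Laplacian can be approximated within the factor $C_\ast$ in $\Ot(m+n)$ operations, with high probability.
If there are no isolated vertices, the same holds for the normalized Laplacian.
\end{corollary}

\section{Conclusion}
\label{sec:concl}
We have shown that the entire spectrum of a network with detailed balance can be computed within an absolute constant factor in nearly linear time, at any temperature.
The spanning tree separates time scales that differ by a power of $n$.
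Within each group of comparable scales, metastable wells account for the slow eigenvalues up to an error proportional to the number of intermediate ones.
The operator \eqref{Y} then leaves only this remainder to be estimated by sampling.

Two questions remain.
The first is whether relative error $\eps$ can be reached for all eigenvalues in nearly linear time.
Eq.~\eqref{fine} achieves it, up to a constant multiple of $\eps$, where the spectrum is sparse and also where $\lambda_{k\pm e_k}$ are within a factor $1\pm\eps$ of $\lambda_k$. It leaves open the case of a narrow gap inside a crowded part of the spectrum.
The second is whether a variant with moderate constants can be made practical for networks such as the Lennard-Jones clusters.

\appendix
\section{Proof of Lemma \ref{lem:round}}
\begin{proof}
If $f$ is supported in $A\cup A'$, then $\|\Pi_0f\|\le\delta\|f\|$. On the remaining eigenspaces of $K$ we have $0\le\kappa-\kappa^2\le\delta$. Hence
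\begin{equation}
\label{idem}
\|(K-K^2)f\|\le2\delta\|f\| .
\end{equation}

\emph{A subset of $A'$ with very small leakage.}
Let $g=K\one_A$ and $Z_\theta=\{x:g(x)>\theta\}\subseteq A'$ for $0.99\le\theta\le0.995$.
Since $\sum_x\pi_xg(x)=\pi(A)$, we have $\pi(A')\le\pi(A)/0.99$.
Since $\sum_{x\in A}\pi_x(1-g(x))\le10^{-3}\pi(A)$, we have $\pi(Z_\theta)\ge0.8\,\pi(A)$.
By Eq.~\eqref{idem},
$$
\frac12\sum_{x,y}w(x,y)(g(x)-g(y))^2=\ip g{(K-K^2)\one_A}\le2\delta\,\pi(A).
$$
Therefore, by the Cauchy--Schwarz inequality,
$$
\int_{0.99}^{0.995}w(Z_\theta,\Omega\setminus Z_\theta)\,d\theta\le\sum_{x\in A'}\sum_yw(x,y)|g(x)-g(y)|=O(\sqrt\delta)\,\pi(A).
$$
So some $Z=Z_\theta$ has $\alpha:=w(Z,\Omega\setminus Z)/\pi(Z)=O(\sqrt\delta)$. By interlacing, $\kappa_2(Z)\le0.8$.

\emph{One step of $K$ nearly equilibrates $Z$.}
Let $X'\subseteq Z$ and $f=\one_{X'}$. Since $0\le Kf\le K\one_Z\le1$,
$$
\|Kf-K_Zf\|^2=\sum_{x\notin Z}\pi_x(Kf)(x)^2\le\alpha\,\pi(Z).
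$$
On $Z$ we have $K_Z^2f-K_Zf=K(K_Zf-Kf)+(K^2-K)f$. With Eq.~\eqref{idem}, this gives
$$
\|(I-K_Z)K_Zf\|=O(\delta^{1/4})\sqrt{\pi(Z)} .
$$
Let $\psi$ be a unit top eigenvector of $K_Z$, with eigenvalue $\kappa_1\le1$. On the orthogonal complement of $\psi$ we have $I-K_Z\succeq0.2I$.
Hence $K_Zf$ is within $O(\delta^{1/4})\sqrt{\pi(Z)}$ of $\kappa_1\ip f\psi\psi$.
The unit vector $\psi_0=\one_Z/\sqrt{\pi(Z)}$ satisfies $\ip{\psi_0}{(I-K_Z)\psi_0}=\alpha$. So, with a suitable sign of $\psi$, $\|\psi-\psi_0\|=O(\sqrt\alpha)=O(\delta^{1/4})$.
It follows that, for all $X,X'\subseteq Z$,
\begin{equation}
\label{mix}
w(X,X')\le\frac{\pi(X)\pi(X')}{\pi(Z)}+O(\delta^{1/4})\,\pi(Z).
\end{equation}

\emph{The deletion process stops early.}
Suppose that $\core(Z)=\emptyset$. Then the states of $Z$ can be ordered as $x_1,x_2,\ldots$ so that
$$
K\big(x_i,\,(\Omega\setminus Z)\cup\{x_1,\ldots,x_{i-1}\}\big)>\eta\qquad\text{for every }i .
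$$
Let $X$ be the shortest initial segment with $\pi(X)\ge\eta\pi(Z)/2$, and let $X'$ be $X$ without its last state. Then $\pi(X')<\eta\pi(Z)/2$.
Multiplying by $\pi_{x_i}$, summing over $X$, and using Eq.~\eqref{mix}, we get
$$
\eta\,\pi(X)\le w(X,\Omega\setminus Z)+w(X,X')\le\frac\eta2\,\pi(X)+O(\delta^{1/4})\,\pi(Z).
$$
Thus $\eta^2/4=O(\delta^{1/4})$, which is false when $\delta$ is sufficiently small in terms of $\eta$.
Hence $\emptyset\neq\core(Z)\subseteq\core(A')$.
\end{proof}

\end{document}
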